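# Every regular Stokes wave is transversely unstable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every regular Stokes wave, of any amplitude and in any finite or infinite depth, is spectrally unstable in three dimensions. Instability occurs for every longitudinal Floquet exponent, including perturbations with the period of the wave. We adapt the two-mode resonance argument of Creedon, Nguyen and Strauss to resonances of high order, where no smallness of the wave is needed. The coupling between the two modes is then exponentially small. We show that it does not vanish identically by continuing it analytically to a turning point near the crest.

## 1. Introduction

### 1.1 Setting

Fix $g>0$ and $0<H\le\infty$. A *Stokes wave* is a steady flow in $\Omega=\{-H<Z<\eta(X)\}$, seen in the frame of the wave, with period normalised to $2\pi$. Its velocity $V=(V_1,V_2)$ is divergence free, curl free and tangent to $\partial\Omega$. If $H=\infty$, it tends to a constant horizontal vector as $Z\to-\infty$. On the surface, $\frac12|V|^2+g\eta$ is constant. As usual we require that:

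- $\eta$ and $V_1$ are even in $X$, $V_2$ is odd, and $\eta$ is nonconstant and nonincreasing on $[0,\pi]$;
- the wave is *regular*: the flow is smooth up to the surface, and $V\neq0$ there.

These are the classical waves whose amplitudes range from zero up to that of the highest wave [KN, To]. The highest wave itself has a corner and is excluded. By Lewy's theorem [Le], $\eta$ is real analytic and $V$ extends analytically across the surface.

Orient the flow so that $V_1<0$ on the surface, and put
$$U=-V_1(X,\eta(X)),\qquad q=U\sqrt{1+\eta_X^2},\qquad a=g+U(U\eta_X)_X .$$
Let $Y$ be the transverse variable. In Alinhac's good unknowns, the linearised three-dimensional water wave equations have the solution $e^{\lambda t+i\alpha Y}v(X)$ exactly when
$$\lambda v=\begin{pmatrix}\partial_X\circ U&G_\alpha\\-a&U\partial_X\end{pmatrix}v. \tag{1}$$
See [CNS1, §2.2] and [JRSY, §2]; the derivation does not use smallness. Here $G_\alpha f=(F_Z-\eta_XF_X)|_{Z=\eta}$, where $\Delta F=\alpha^2F$ in $\Omega$, $F=f$ on the surface, and $F_Z=0$ on the bottom ($F$ decays if $H=\infty$).

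Let $\mathcal L_{\alpha,\mu}$ be the operator in (1), acting on functions with $v(X+2\pi)=e^{2\pi i\mu}v(X)$. The wave is *spectrally unstable* if $\mathcal L_{\alpha,\mu}$ has an eigenvalue with positive real part for some real $\alpha,\mu$.

### 1.2 Previous results

To my knowledge, all unconditional instability theorems for Stokes waves assume small amplitude.

- For $\alpha=0$, the Benjamin–Feir instability was proved by Bridges–Mielke [BM] and Nguyen–Strauss [NS], and described fully by Berti–Maspero–Ventura [BMV]. High-frequency instabilities are treated in [HY, BCMV].
- Creedon, Nguyen and Strauss proved transverse instability with $\mu=0$ in deep water [CNS1], and at all but finitely many finite depths [CNS2].
- Jiao, Rodrigues, Sun and Yang [JRSY] proved three-dimensional instability at every finite depth, for suitable $\mu$.
- Berti, Maspero and Radakovic [BMR] proved instability along McLean's resonance curves of orders 2 and 3 in deep water. For higher orders they give a criterion, namely the nonvanishing of an analytic function.

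At finite amplitude there are numerical studies, such as [Mc]. There are also rigorous bifurcation criteria whose hypotheses are checked numerically [DP, DMP]. The spectral stability of large-amplitude Stokes waves is listed as an open problem in [JRSY, §1].

### 1.3 New results

**Theorem 1.** *Every regular Stokes wave is spectrally unstable. More precisely, there are constants $c,C,\alpha_*>0$, depending on the wave, such that:*

1. *For every $\mu\in\mathbb R$ there are $\alpha_j\to\infty$ and eigenvalues $\lambda_j$ of $\mathcal L_{\alpha_j,\mu}$, with smooth eigenfunctions, satisfying*
$$e^{-C\sqrt{\alpha_j}}\le\operatorname{Re}\lambda_j\le e^{-c\sqrt{\alpha_j}}.$$
2. *For every $\alpha\ge\alpha_*$ outside a locally finite set, there is a $\mu$ for which $\mathcal L_{\alpha,\mu}$ has an eigenvalue with positive real part.*

This follows from the instability of all resonance curves of sufficiently high order. Define
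$$\tau(X)=\int_0^X\frac{dX'}{U},\qquad \tau_0=\frac{\tau(2\pi)}{2\pi},\qquad W_s=\frac{a^{1/2}(q^2-s^2)^{1/4}}{U^{3/2}},\qquad \Phi(s)=\frac1{2\pi}\int_0^{2\pi}W_s\,dX .$$

**Theorem 2.** *Fix a regular Stokes wave and $S>0$. For every sufficiently large integer $n$ there are real-analytic functions $\alpha_n,\mu_n:[-S,S]\to\mathbb R$ and $\beta_n:[-S,S]\to\mathbb C$ with*
$$\alpha_n(\omega)=\frac{n^2}{4\Phi(i\omega)^2}+O(1),\qquad \mu_n(\omega)=\tau_0\,\omega\,\alpha_n(\omega)+\frac n2+O(1), \tag{2}$$
*and with the following properties.*

1. *Wherever $\beta_n(\omega)\ne0$, the operator $\mathcal L_{\alpha_n(\omega),\mu_n(\omega)}$ has eigenvalues*
$$\lambda_\pm=i\omega\alpha_n(\omega)\pm\tau_0^{-1}|\beta_n(\omega)|\,\bigl(1+O(1/n)\bigr).$$
2. *The function $\beta_n$ has at most $Cn$ zeros, and $|\beta_n|\le e^{-cn}$.*
3. *For each $\mu\in\mathbb R$, at least $cn^2$ values of $\omega$ satisfy both $\mu_n(\omega)\in\mu+\mathbb Z$ and $|\beta_n(\omega)|\ge e^{-Cn}$.*

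*The constants and the threshold for $n$ depend only on the wave and on $S$.*

These are statements about the linearised equations in three dimensions. We make no claim about nonlinear instability, the case $\alpha=0$, or the largest growth rate.

### 1.4 Method

The key idea of [CNS1] is to tune the transverse wave number so that two modes of opposite energy collide. The problem reduces to an analytic $2\times2$ matrix, and instability follows if its off-diagonal entry is nonzero. In [CNS1] that entry is computed by expanding in the amplitude.

We use the same mechanism with small parameter $1/n$, where $n$ is the order of the resonance. The off-diagonal entry now vanishes to all orders in $1/n$. As observed in [BMR], analyticity means that it suffices to find one point of the resonance curve where the entry is nonzero.

We find such a point off the physical part of the curve. We continue the ratio $s=\lambda/\alpha$ from the imaginary axis to real values just below the fluid speed at the crest. A complex zero of $q^2-s^2$ then lies close to the crest, and we can shift $X$ up to it. An explicit Bessel equation shows that this turning point couples the two modes.

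The role of complex turning points in exponentially small reflection is classical [PK]. The shifting argument follows Aguilar and Combes [AC].

Throughout, $A\asymp B$ means that $A/B$ lies between two positive constants. Roots are principal branches.

## 2. The crest

**Lemma 3.** *We have $a>0$. Modulo $2\pi$, the functions $U$ and $q$ attain their common minimum $q_0=U(0)=q(0)$ only at $X=0$. Moreover $U''(0)>0$ and $q''(0)>0$.*

*Proof.* The pressure $\mathsf p=\text{const}-gZ-\frac12|V|^2$, normalised to vanish on the surface, is superharmonic. It has no minimum on the bottom, where $\mathsf p_Z=-g$. If $H=\infty$, it tends to $+\infty$ with depth. Hence $\mathsf p>0$ in $\Omega$, and Hopf's lemma gives $\mathsf p_Z<0$ on the surface.

On the surface $V=-U(1,\eta_X)$ and $\mathsf p_X=-\eta_X\mathsf p_Z$. The Euler and Bernoulli equations therefore give
$$a=-\mathsf p_Z>0,\qquad UU_X=-a\eta_X,\qquad qq_X=-g\eta_X .$$
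It remains to exclude $\eta''(0)=0$.

In that case $\eta_X=O(X^3)$ and $U=q_0+O(X^4)$. The holomorphic function $V_1-iV_2+q_0$ is then $O(X^3)$ along the surface, so $V_2$ vanishes to order at least three at the crest. By the maximum principle, $V_2\geq0$ in $\Omega\cap\{0<X<\pi\}$, and $V_2\not\equiv0$. Its leading Taylor term is thus a nonzero homogeneous harmonic polynomial of degree at least three that is nonnegative on a quadrant. No such polynomial exists. ∎

## 3. The conjugated Dirichlet–Neumann operator

Eliminating $v_1$ from (1) gives an equivalent equation for $f=v_2$:
$$\Bigl(\partial_X-\frac\lambda U\Bigr)\frac{U^2}a\Bigl(\partial_X-\frac\lambda U\Bigr)f+G_\alpha f=0. \tag{3}$$
Since $G_\alpha$ has order one, weak $H^1$ solutions of (3) are smooth. We set
$$h=\frac2n,\qquad \alpha=\frac\gamma{h^2},\qquad \lambda=s\alpha,\qquad f=e^{s\alpha\tau+i\nu X}u,$$
where $u$ is multiplied by $(-1)^n$ under a shift by $2\pi$. All function spaces on a period carry this condition. For $\gamma>0$, $s=i\omega$ and real $\omega,\nu$, the Floquet exponent of $f$ is
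$$\mu=\tau_0\omega\alpha+\nu+n/2. \tag{4}$$

Write $D=-i\partial_x$, $\|\cdot\|$ for the $L^2$ norm, and $\|u\|_{\pm1}=\|(1+h^2D^2)^{\pm1/2}u\|$. For operators, $O(\cdot)$ refers to the norm from $H^1$ to $H^{-1}$ with these norms.

### 3.1 Definition for complex parameters

Fix a strip about $\mathbb R$ in which $\eta,U,a$ are holomorphic and $U$, $a$, $1+\eta_X^2$, $1+\eta/H$ have positive real part. A *chart* is a function $X=\mathcal X(x)$, holomorphic near $\mathbb R$ with values in that strip, such that $\mathcal X(x)-x$ is $2\pi$-periodic and $\operatorname{Re}\mathcal X'>0$. Functions of $X$, including $\eta_X$, are regarded as functions of $x$. All charts used below lie in compact families, and $\gamma,s,\nu$ stay bounded.

For $-H<z<0$, with $1/\infty=0$, put
$$\ell=\mathcal X',\qquad b=\frac{U^2}{a\ell},\qquad \rho=1+\frac\eta H,\qquad \chi=1+\frac zH,\qquad \theta=\frac{\gamma s}U+ih^2\nu .$$
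Let $M(x,z)$ be the complex symmetric $3\times3$ matrix defined by
$$M(\xi,\zeta,1)\cdot(\xi,\zeta,1)=m(\xi,\zeta):=\ell\rho\Bigl[\Bigl(\frac\xi\ell-\frac{\chi\eta_X\zeta}\rho-i\theta\Bigr)^2+\frac{\zeta^2}{\rho^2}+\gamma^2\Bigr]. \tag{5}$$
For $H^1$ functions on one period of $\mathbb R\times(-H,0)$, set
$$\mathsf DF=(h^2D_xF,\;h^2D_zF,\;F),\qquad \mathfrak b(F,K)=h^{-2}\iint M\,\mathsf DF\cdot\overline{\mathsf DK},\qquad [F]^2=h^{-2}\iint|\mathsf DF|^2 .$$
Since $M$ is symmetric, $\operatorname{Re}M\ge cI$ implies $\operatorname{Re}\mathfrak b(F,F)\ge c[F]^2$.

Suppose this holds for some $c>0$. By Lax–Milgram, each $u\in H^{1/2}$ is the trace at $z=0$ of a unique $F$ such that $\mathfrak b(F,K)=0$ for all $K$ with zero trace. Define $N$ by
$$\langle Nu,v\rangle=\mathfrak b(F,K)\qquad\text{for any $K$ with trace $v$},$$
and put
$$T=h^2(D+\nu\ell)\,b\,(D+\nu\ell)-N. \tag{6}$$
We record three properties.

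- For fixed $h$, the operator $N:H^{1/2}\to H^{-1/2}$ is bounded. It depends holomorphically on any parameter on which $M$ does.
- The form $\langle Tu,v\rangle$ is invariant under real changes of the variable $x$, because $\ell^{-1}D$ and $\ell\,dx$ are.
- Suppose the chart is real, $\gamma>0$, $s\in i\mathbb R$ and $\nu\in\mathbb R$. Substituting $Z=z+\chi\eta$ in the weak formulation of $\Delta F=\alpha^2F$ gives
$$N=h^2\ell\,e^{-s\alpha\tau-i\nu X}\,G_\alpha\,e^{s\alpha\tau+i\nu X}.$$
In this case $Tu=0$ is exactly (3).

### 3.2 Asymptotics

Define
$$R=\sqrt{q^2-s^2},\qquad P=\frac{\gamma\ell R}U=\gamma\,b\,\ell^2W_s^2,\qquad r_\pm=\frac{\gamma\rho U}{q^2}\,(R\pm s\eta_X).$$

**Lemma 4.** *Suppose that $h\le\delta\le1$ and*
$$\operatorname{Re}M\ge c\delta I,\qquad \operatorname{Re}(q^2-s^2)\ge c\delta,\qquad \operatorname{Re}r_\pm\ge c\delta^{1/2}. \tag{7}$$
*Then $N=P+O(h\delta^{-1/2})$. If $\delta=1$, then $N=P-ih^2sR^{-1}D+O(h^2)$.*

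*Proof.* Let $M^0=(m_{jk})$ be the value of $M$ at $z=0$, $\nu=0$. Then $|M-M^0|\le C(|z|+h^2)$. With $\theta=\gamma s/U$,
$$m_{12}=-\eta_X,\quad m_{13}=-i\rho\theta,\quad m_{22}=\frac{\ell(1+\eta_X^2)}\rho,\quad m_{23}=i\ell\theta\eta_X,\quad m_{33}=\ell\rho(\gamma^2-\theta^2).$$
Thus $P^2=m_{22}m_{33}-m_{23}^2$ and $r_\pm=(P\mp im_{23})/m_{22}$. In particular,
$$-ir_+\ \text{ and }\ ir_-\ \text{ are the roots of }\ m_{22}\zeta^2+2m_{23}\zeta+m_{33}. \tag{8}$$

For $u,v\in H^1$ put $F_0=ue^{r_+z/h^2}$ and $\overline{K_0}=\bar ve^{r_-z/h^2}$. Let $\mathfrak b_0$ be the form obtained from $\mathfrak b$ by replacing $M$ with $M^0$ and setting its first row and column to zero. For $K$ with trace $k$, integration by parts in $z$ and (8) give
$$\mathfrak b_0(F_0,K)=\int Pu\bar k\,dx .$$
If $H<\infty$, there is also a bottom term $O(e^{-c/h})\|u\|[K]$, which is negligible throughout.

Let $J=(|u|+|hu'|)\exp\bigl(c\delta^{1/2}z/(2h^2)\bigr)$. Since $|r_\pm'|\le C\delta^{-1/2}$ and $h^2/\delta\le h$, we have $|\mathsf DF_0|\le CJ$ and
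$$|M-M^0|\,|\mathsf DF_0|+|h^2D_xF_0|+\bigl|h^2D_x\bigl((m_{13}-ir_+m_{12})F_0\bigr)\bigr|\le ChJ .$$
Also $h^{-2}\iint J^2\le C\delta^{-1/2}\|u\|_1^2$. In $(\mathfrak b-\mathfrak b_0)(F_0,K)$, integrate the term $(m_{13}-ir_+m_{12})F_0\,\overline{h^2D_xK}$ by parts in $x$. Cauchy–Schwarz then gives
$$[F_0]\le C\delta^{-1/4}\|u\|_1,\qquad \Bigl|\mathfrak b(F_0,K)-\int Pu\bar k\Bigr|\le Ch\delta^{-1/4}\|u\|_1[K]. \tag{9}$$
The same argument gives the corresponding estimates with $K_0$ in the second slot.

The exact extension of $u$ is $F_0+F_1$, where $F_1$ has zero trace and $\mathfrak b(F_1,F_1)=-\mathfrak b(F_0,F_1)$. By (7) and (9), $[F_1]\le Ch\delta^{-5/4}\|u\|_1$. The estimate for $K_0$, applied to $\mathfrak b(F_1,K_0)$, now gives
$$\langle Nu,v\rangle=\mathfrak b(F_0,K_0)+O(h^2\delta^{-3/2})\|u\|_1\|v\|_1 .$$
Together with (9) and $h\le\delta$, this proves the first assertion.

Now let $\delta=1$. In $\mathfrak b(F_0,K_0)$, the terms containing $M-M^0$, $r_\pm'$ or $m_{11}$ are $O(h^2)\|u\|_1\|v\|_1$. Integrating the other terms in $z$ gives
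$$\int Pu\bar v+h^2\int\frac{(m_{13}+ir_-m_{12})\,Du\,\bar v+(m_{13}-ir_+m_{12})\,u\,\overline{Dv}}{r_++r_-}.$$
Move the derivative off $v$, with another error of the same size. The coefficient of $h^2Du\,\bar v$ becomes $(m_{13}m_{22}-m_{12}m_{23})/P=-is/R$. ∎

## 4. Reduction to a 2×2 matrix

Fix $s_1\in(0,q_0)$, to be specified in §5, and let
$$\Sigma=[0,s_1]\cup i[-S,S].$$
For $s\in\Sigma$ we have $W_s>0$. Hence
$$\Phi(s)\,x=\int_0^{\mathcal X_s(x)}W_s\,dX$$
defines a real chart $\mathcal X_s$. By the implicit function theorem, it extends to a holomorphic family of charts for $s$ near $\Sigma$. In these charts $\ell=\Phi/W_s$, so $P=\gamma\Phi^2b$.

We check (7) with $\delta=1$ for $s\in\Sigma$, $\gamma=\Phi^{-2}$ and $\nu=0$.

- If $s$ is imaginary, then $M$ is real and positive definite by (5), and $\operatorname{Re}r_\pm=\gamma\rho UR/q^2>0$.
- If $s$ is real, then $s<\min U$ by Lemma 3. The claim follows from
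$$\operatorname{Re}m=\ell\rho\Bigl[\Bigl(\frac\xi\ell-\frac{\chi\eta_X\zeta}\rho\Bigr)^2+\frac{\zeta^2}{\rho^2}+\gamma^2\Bigl(1-\frac{s^2}{U^2}\Bigr)\Bigr]$$
and $R^2-s^2\eta_X^2=(U^2-s^2)(1+\eta_X^2)$.

By continuity, (7) persists on the closure of a bounded, simply connected neighbourhood $\mathcal O$ of $\Sigma$, for $\gamma$ near $\Phi^{-2}$, bounded $\nu$ and small $h$. The set $\mathcal O$ does not depend on $n$.

Put $j_s=-isa/(2U^2R)$ and $\nu_0(s)=\frac1{2\pi}\int_0^{2\pi}j_s\,dX$. Introduce complex detuning parameters $|\kappa|,|\epsilon|\le1/20$ by
$$\gamma=(1+2h\kappa)\Phi(s)^{-2},\qquad \nu=\nu_0(s)+\epsilon .$$
Lemma 4 gives
$$b^{-1/2}Tb^{-1/2}=h^2D^2+2h^2\ell(\nu-j_s)D-1-2h\kappa+O(h^2).$$
The function $\varphi(x)=\epsilon x+\int_0^{\mathcal X_s(x)}(j_s-\nu)\,dX$ is periodic. Conjugating by $e^{i\varphi}$, we obtain
$$\tilde T:=e^{-i\varphi}b^{-1/2}Tb^{-1/2}e^{i\varphi}=h^2D^2-1+2h(\epsilon hD-\kappa)+O(h^2). \tag{10}$$

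Let $\Pi$ be the orthogonal projection onto the two modes $e_\pm=(2\pi)^{-1/2}e^{\pm inx/2}$. Every other frequency $k\in n/2+\mathbb Z$ satisfies
$$|h^2k^2-1|\ge\tfrac h3(1+h^2k^2).$$
By a Neumann series, $(1-\Pi)\tilde T(1-\Pi)$ is invertible on $\ker\Pi$, with inverse of norm $O(1/h)$. The off-diagonal blocks of $\tilde T$ are $O(h^2)$.

Consequently, for each $\mathbf c\in\mathbb C^2$ there is a unique $\tilde u$ with $\Pi\tilde u=\sum_\pm\mathbf c_\pm e_\pm$ and $(1-\Pi)\tilde T\tilde u=0$. It satisfies
$$\tilde T\tilde u=2h\sum_\pm(E\mathbf c)_\pm e_\pm,\qquad E=\begin{pmatrix}\epsilon-\kappa&0\\0&-\epsilon-\kappa\end{pmatrix}+O(h). \tag{11}$$
Here $2hE$ is the Schur complement of $\tilde T$. The matrix $E$ is holomorphic in $(s,\kappa,\epsilon)$. It is Hermitian when $s$ is imaginary and $\kappa,\epsilon$ are real, since $\tilde T$ is then symmetric.

By Cauchy's estimates, the map
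$$(\kappa,\epsilon)\mapsto\bigl(\kappa+\tfrac12(E_{++}+E_{--}),\ \epsilon-\tfrac12(E_{++}-E_{--})\bigr)$$
is a contraction of a smaller polydisc. Its fixed point $(\kappa_n(s),\epsilon_n(s))=O(h)$ is holomorphic in $s\in\mathcal O$ and real for $s\in i[-S,S]$. From now on we use these values, so that
$$E=\begin{pmatrix}0&B_n^+(s)\\B_n^-(s)&0\end{pmatrix}.$$
For $s=i\omega$, define $\alpha_n=\gamma/h^2$, define $\mu_n$ by (4), and put
$$\beta_n(\omega)=B_n^+(i\omega)=\overline{B_n^-(i\omega)}.$$
Then (2) holds. By Cauchy's estimates, its error terms also have bounded derivatives.

**Upper bound for the coupling.** Translate the chart, $b$ and $\varphi$ by $x\mapsto x+w$. Estimates (10) and (11) hold uniformly for $w$ in a small fixed complex disc. For real $w$, the off-diagonal entries become $e^{\pm inw}B_n^\pm$. By holomorphy this is true for complex $w$ too. These entries are $O(h)$, so for large $n$
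$$|B_n^\pm|\le e^{-cn}\quad\text{on }\mathcal O. \tag{12}$$

**Proof of Theorem 2(1).** Fix $s=i\omega$ with $\beta=\beta_n(\omega)\ne0$. Keep $\alpha$, $\mu$, the real chart and the substitution $f=e^{s\alpha\tau+i\nu X}u$ fixed, and let $\lambda=s\alpha+\lambda'$.

Equation (3) then changes (6) only by replacing $\nu$ with $\nu+i\lambda'/U$ in the differential part. For $|\lambda'|\le h$, this adds
$$2ih^2\lambda'(\ell/U)D+O(h^2|\lambda'|)$$
to $\tilde T$. The off-diagonal blocks remain $O(h^2)$ and change by $O(h|\lambda'|)$. The inverse of the complementary block changes by $O(|\lambda'|/h)$. The function $\ell/U$ has mean $\tau_0$, and its Fourier coefficients of order $\pm n$ are $O(h)$. The reduced matrix is therefore
$$E(\lambda')=\begin{pmatrix}i\tau_0\lambda'&\beta\\\bar\beta&-i\tau_0\lambda'\end{pmatrix}+O(h|\lambda'|).$$
By (12), this formula applies on the disc $|\lambda'|\le2|\beta|/\tau_0$. On that disc,
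$$\det E(\lambda')=\tau_0^2\lambda'^2-|\beta|^2+O(h|\beta|^2).$$
Rouché's theorem gives zeros $\lambda'=\pm\tau_0^{-1}|\beta|(1+O(h))$. Each yields a nonzero solution of (3). ∎

The main remaining task is a lower bound for the coupling.

## 5. The turning point

### 5.1 A second chart

Define a real odd chart $\mathcal Y$ by
$$\int_0^{\mathcal Y(x)}W_{q_0}\,dX=c_0^{1/4}\int_0^x(1-\cos x')^{1/4}\,dx',$$
with $c_0>0$ chosen so that $\mathcal Y(2\pi)=2\pi$. By Lemma 3, near zero each integral is $\operatorname{sgn}(y)|y|^{3/2}$ times a positive analytic function of its upper limit $y$. Taking $2/3$ powers shows that $\mathcal Y$ is analytic at $0$ with $\mathcal Y'(0)>0$. Away from $2\pi\mathbb Z$ this is clear.

In this chart, with the positive even analytic function $k=\ell^4a^2U^{-6}$,
$$k\,(q^2-s^2)=c_0(1-\cos x)+(q_0^2-s^2)\,k. \tag{13}$$

By Lemma 3, $q^2(\mathcal Y(it))$ is real and strictly decreasing for small $t\ge0$. For a small $\sigma>0$, set
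$$s_1=q(\mathcal Y(i\sigma))\in(0,q_0),\qquad\text{so that}\quad q_0-s_1=O(\sigma^2).$$

**Lemma 5.** *Fix $\sigma$ sufficiently small. Let $s=s_1-\delta$ with $0\le\delta\le\sigma^2$, let $\nu=0$, and let $\gamma$ lie in a compact subset of $(0,\infty)$. The following hold for $|x|\le\pi$.*

*(a) In the charts $\mathcal Y(\cdot+it)$ with $0\le t\le\sigma$,*
$$\operatorname{Re}(q^2-s^2)\ge c(\delta+x^2),\qquad \operatorname{Re}M\ge c(\delta+x^2)I .$$

*(b) In the chart $\mathcal Y(\cdot+i\sigma)$ we have $\operatorname{Re}r_\pm\ge c\delta^{1/2}$. Moreover $Q:=P/b$ satisfies, for some $c_1>0$,*
$$|\arg Q|\le\frac\pi3,\quad |Q|^2\asymp\delta+|x|,\quad \operatorname{Im}Q^2\asymp\sin x,\quad Q^2=ic_1\gamma^2x+O(\delta+x^2). \tag{14}$$

*Proof.* We use an elementary fact. Suppose a smooth even periodic function has its only minimum at $0$, and this minimum is nondegenerate. Then every $C^2$-close even periodic function $d$ satisfies $d(x)\ge d(0)+cx^2$ on $[-\pi,\pi]$. This follows from convexity near $0$ and continuity elsewhere.

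(a) Applying this fact to $\operatorname{Re}q^2(\mathcal Y(x+it))$ gives the first inequality.

For the second, rescale $(\xi,\zeta)$ so that $\gamma=1$. For small $t$, the upper left $2\times2$ block of $\operatorname{Re}M$ is uniformly positive definite. It therefore suffices to bound from below its Schur complement
$$d(x)=\min_{\xi,\zeta\in\mathbb R}\operatorname{Re}m(\xi,\zeta),$$
which is smooth in $x$, $t$, $s$ and $\chi\in[0,1]$.

Under $x\mapsto-x$, the functions $\ell,\rho,U$ are conjugated and $\eta_X$ becomes $-\overline{\eta_X}$. So $m(\xi,\zeta)$ becomes $\overline{m(-\xi,\zeta)}$, and $d$ is even. At $t=0$, $s=q_0$ we have $d=\ell\rho(1-q_0^2/U^2)$. By Lemma 3 and the fact above, $d(x)\ge d(0)+cx^2$ for small $\sigma$.

At $x=0$, the numbers $\ell,\rho,U$ are positive, and $\eta_X=i\vartheta$ with $\vartheta$ real and small. With $\zeta'=\zeta/\rho$,
$$\operatorname{Re}m=\ell\rho\bigl[\xi^2/\ell^2-(\chi\vartheta\zeta'+s/U)^2+\zeta'^2+1\bigr].$$
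Minimising, and using $q^2=U^2(1-\vartheta^2)\ge s_1^2$, we get
$$d(0)=\ell\rho\Bigl(1-\frac{s^2}{U^2(1-\chi^2\vartheta^2)}\Bigr)\ge\ell\rho\Bigl(1-\frac{s^2}{s_1^2}\Bigr)\ge c\delta .$$

(b) We have $Q=\gamma\ell^2aU^{-3}R$. By (a), $|\arg R|\le\pi/4$, and the other factor has argument $O(\sigma)$. This gives the bound on $\arg Q$.

By (13),
$$\gamma^{-2}\operatorname{Im}Q^2=c_0\sin x\sinh\sigma+(q_0^2-s^2)\operatorname{Im}k(x+i\sigma).$$
The cosine series of $k$ shows that $|\operatorname{Im}k(x+i\sigma)|\le C\sigma|\sin x|$, with $C$ independent of $\sigma$. Since $q_0^2-s^2=O(\sigma^2)$, we get $\operatorname{Im}Q^2\asymp\sin x$. The other claims in (14) now follow from (a), from $Q^2(0)=O(\delta)$, and from the evenness of $\operatorname{Re}Q^2$.

At $x=0$, the factor $\rho U/q^2$ is positive and $\eta_X$ is imaginary. Hence, for $|x|\le x_0$ with $x_0$ small,
$$\operatorname{Re}r_\pm\ge c(\delta+|x|)^{1/2}-C|x|\ge c'(\delta+|x|)^{1/2}.$$
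For $x_0\le|x|\le\pi$ and $0\le\delta\le\sigma^2$, part (a) and (8) show that $\operatorname{Re}r_\pm\ne0$. By continuity and compactness, $\operatorname{Re}r_\pm\ge c$ there. ∎

We fix this $\sigma$, and use the resulting $s_1$ in §4.

### 5.2 An estimate of codimension one

**Proposition 6.** *Let $\delta=h^{9/10}$ and $s=s_1-\delta$. Let $\nu=O(1)$ and $\gamma=\gamma_0+O(h^2)$, with $\gamma_0$ in a compact subset of $(0,\infty)$. Let $T$ be the operator (6) in the chart $\mathcal Y(\cdot+i\sigma)$. For small $h$ there is a linear functional $\Lambda$ on $H^1$ such that*
$$\|u\|_1\le Ch^{-1/2}\|Tu\|_{-1}\qquad\text{whenever }\Lambda u=0 .$$

*Proof.* Lemma 5 gives (7), since perturbations of size $h^2$ are negligible compared with $\delta$. Let $Q$ correspond to $\gamma_0$ and put $L=h^2D^2-Q$. Lemma 4 gives
$$T=bL+O(h^{11/20}).$$
Multiplication by $b^{-1}$ is uniformly bounded on $H^{-1}$, and $11/20>1/2$. So it suffices to prove the estimate for $L$.

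*Step 1. If $u\in H^2(\mathbb R)$ is supported in $[-3,3]$, then $\|u\|\le Ch^{-2/5}\|Lu\|$.*

Suppose this fails along a sequence $h\to0$, along which $\gamma_0$ converges. Put $x=h^{4/5}y$ and $Q_h(y)=h^{-2/5}Q(h^{4/5}y)$. We obtain functions $v_h$ with
$$\|v_h\|=1,\qquad \|v_h''+Q_hv_h\|\to0 .$$
By (14) and $\delta=o(h^{4/5})$, we have $Q_h\to c_2(iy)^{1/2}$ locally uniformly, with $c_2>0$. Also, for $1\le|y|\le3h^{-4/5}$,
$$\operatorname{sgn}(y)\operatorname{Im}Q_h\asymp|Q_h|\asymp|y|^{1/2}.$$

Let $\psi$ be real and smooth, with $\psi=\operatorname{sgn}y$ for $|y|\ge1$. Pair the equation with $\psi v_h$ and take imaginary parts. Then pair it with $v_h$. This gives
$$\int|Q_h||v_h|^2\le C(1+\|v_h'\|),\qquad \|v_h'\|^2\le\int|Q_h||v_h|^2+o(1).$$
Thus $\|v_h'\|$ and $\int|y|^{1/2}|v_h|^2$ are bounded, and a subsequence converges in $L^2(\mathbb R)$. After rescaling $y$, the limit is a nonzero function $v\in L^2\cap C^1$ with
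$$v''=-(iy)^{1/2}v. \tag{15}$$

Let $\mathcal K(y)=y^{1/2}K_{2/5}\bigl(\tfrac45y^{5/4}\bigr)$, where $K_{2/5}$ is the modified Bessel function. It solves $\mathcal K''=y^{1/2}\mathcal K$. It decays on the rays $|\arg y|<2\pi/5$, while the independent solution grows exponentially there. Its series expansion shows that $\mathcal K(0)\ne0$ and $\mathcal K'(0)\ne0$. Hence
$$v(y)=A_+\mathcal K(e^{-3\pi i/10}y)\quad(y>0),\qquad v(y)=A_-\mathcal K(e^{3\pi i/10}|y|)\quad(y<0).$$
Continuity of $v$ gives $A_+=A_-$. Continuity of $v'$ then gives $A_+\cos(3\pi/10)=0$. So $v=0$, a contradiction.

*Step 2. Let $p=Q^{1/2}$. If $u\in H^2(\mathbb R)$ is supported in $I=[2,2\pi-2]$ and $(hD-p)u(\pi)=0$, then $\|u\|\le Ch^{-1/2}(\|Lu\|+h\|u\|)$.*

On $I$, the function $p$ is bounded in $C^1$ and $|p|\ge c$. By (14), $\operatorname{Im}p\asymp\pi-x$. The functions $u_\pm=(hD\pm p)u$ satisfy
$$(hD\mp p)u_\pm=f_\pm:=Lu\pm h(Dp)u .$$
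Therefore
$$u_\pm(x)=\frac ih\int_{x_\pm}^x\exp\Bigl(\pm\frac ih\int_{x'}^xp\Bigr)f_\pm(x')\,dx',$$
where $x_-=\pi$ and $x_+$ is the endpoint of $I$ on the same side of $\pi$ as $x$.

With these choices, the exponential has modulus at most
$$\exp\bigl(-c\,|(x-\pi)^2-(x'-\pi)^2|/h\bigr)\le e^{-c(x-x')^2/h}.$$
Young's inequality gives $\|u_\pm\|\le Ch^{-1/2}\|f_\pm\|$. Since $u=(u_+-u_-)/(2p)$, the claim follows.

*Step 3. Conclusion.*

Split $u\in H^2$ by a fixed periodic partition of unity adapted to the two intervals. The second cutoff equals $1$ near $\pi$. The commutators with $L$ are $O(h)\|u\|_1$ in $L^2$, and $\|u\|_1\le C(\|u\|+\|Lu\|)$. Steps 1 and 2 therefore give
$$\|u\|_1\le Ch^{-1/2}\|Lu\|\qquad\text{if }(hD-p)u(\pi)=0. \tag{16}$$

For $u\in H^1$, let $v=(1+h^2D^2)^{-1}Lu$. Then $\|v\|_1=\|Lu\|_{-1}$, $u-v\in H^2$ and $L(u-v)=(1+Q)v$. Define $\Lambda u=(hD-p)(u-v)(\pi)$ and apply (16) to $u-v$. ∎

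## 6. The coupling does not vanish identically

**Proposition 7.** *For large $n$ and $s=s_1-h^{9/10}$, we have $\max_\pm|B_n^\pm(s)|\ge e^{-Cn}$.*

*Proof.* The parameters chosen in §4 satisfy $\gamma=\Phi(s)^{-2}+O(h^2)$ and $\nu=O(1)$, as Proposition 6 requires.

For $\mathbf c\in\mathbb C^2$, take $\tilde u$ from (11) and put $u=b^{-1/2}e^{i\varphi}\tilde u$. In the real chart $\mathcal X_s$,
$$Tu=2h\sum_\pm(E\mathbf c)_\pm\,b^{1/2}e^{i\varphi}e_\pm,\qquad \mathbf c_\pm=\int u\,b^{1/2}e^{-i\varphi}e_\mp\,dx .$$
Change variables to the real chart $\mathcal Y$. These identities become
$$Tu=\sum_\pm(E\mathbf c)_\pm\,g_\pm,\qquad \mathbf c_\pm=\int u\,\tilde g_\pm\,dx .$$
Here $g_\pm$ and $\tilde g_\pm$ are obtained from the displayed factors by composing with $x\mapsto\Phi^{-1}\int_0^{\mathcal Y(x)}W_s$ and multiplying by the derivative of this map.

Apart from bounded holomorphic factors, these functions consist of $W_s^{3/2}$ and exponentials of $\int j_s$ and $n\int W_s$, evaluated at $\mathcal Y(x)$. By Lemma 5(a), they extend holomorphically to a neighbourhood of the strip $0\le\operatorname{Im}x\le\sigma$. In that strip $|W_s|\le C$ and $|j_s|\le Ch^{-9/20}\le Cn$. Hence
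$$|g_\pm|+|\tilde g_\pm|\le e^{Cn}.$$

Let $T_w$ be the operator (6) in the chart $\mathcal Y(\cdot+w)$. By Lemma 5(a), it is defined and holomorphic for $w$ near the same strip. We have $\operatorname{Re}b>0$ because $\sigma$ is small, and $N$ is bounded from $H^{1/2}$ to $H^{-1/2}$. Thus
$$\operatorname{Re}\langle T_wv,v\rangle\ge c_h\|v'\|^2-C_h\|v\|^2$$
uniformly in $w$. So there is a finite-rank Fourier multiplier $A$, depending on $h$, for which every $T_w+A:H^1\to H^{-1}$ is invertible.

Both $Tu$ and the trigonometric polynomial $Au$ are holomorphic in the strip. Hence
$$u_w:=(T_w+A)^{-1}\bigl[(Tu+Au)(\cdot+w)\bigr]$$
is holomorphic in $w$ and linear in $\mathbf c$. For real $w$ it equals $u(\cdot+w)$. By the identity theorem, the relations
$$T_wu_w=\sum_\pm(E\mathbf c)_\pm\,g_\pm(\cdot+w),\qquad \mathbf c_\pm=\int u_w\,\tilde g_\pm(\cdot+w)\,dx$$
hold throughout the strip.

Take $w=i\sigma$. Since $\mathbf c$ ranges over a two-dimensional space, we can choose $|\mathbf c|=1$ with $\Lambda u_{i\sigma}=0$. Proposition 6 gives
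$$1\le e^{Cn}\|u_{i\sigma}\|\le Ch^{-1/2}e^{Cn}\|T_{i\sigma}u_{i\sigma}\|_{-1}\le e^{C'n}|E\mathbf c| .$$
The diagonal of $E$ vanishes, so $|E\mathbf c|\le\max_\pm|B_n^\pm(s)|$. ∎

## 7. Proofs of the theorems

**Proof of Theorem 2.** Part (1) and the upper bound in part (2) were proved in §4.

By Proposition 7, one of the functions $B_n^\pm$, call it $B$, satisfies $|B(s_*)|\ge e^{-Cn}$ at a point $s_*\in\Sigma$. By (12), $|B|\le1$ on $\mathcal O$. We claim that there are points $z_1,\dots,z_J$, with $J\le Cn$, such that
$$|B(s)|\ge e^{-Cn}\prod_{j=1}^J|s-z_j|\qquad(s\in\Sigma). \tag{17}$$

Map $\mathcal O$ conformally onto the unit disc, sending $s_*$ to $0$. Since $\Sigma$ is compact, these maps form a compact family. In particular they send $\Sigma$ into a fixed disc of radius $r<1$. Fix $r'\in(r,1)$.

By Jensen's formula, $B$ has at most $Cn$ zeros in the disc of radius $r'$. Divide $B$ by their Blaschke product. The quotient is bounded by $1$, has no zeros in that disc, and has modulus at least $e^{-Cn}$ at $0$. Harnack's inequality bounds its modulus below by $e^{-C'n}$ on the disc of radius $r$. On $\Sigma$, each Blaschke factor has modulus at least $c|s-z_j|$. This proves (17).

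Since $|\beta_n(\omega)|=|B(i\omega)|$, part (2) follows.

For part (3), note that
$$\omega\,\partial_\omega\log W_{i\omega}=\frac{\omega^2}{2(q^2+\omega^2)}<\frac12 .$$
Hence $\omega\Phi(i\omega)^{-2}$ has positive derivative, and (2) gives $\mu_n'\asymp n^2$. The solutions of $\mu_n(\omega)\in\mu+\mathbb Z$ therefore number $\asymp n^2$, and consecutive ones are at distance $\asymp n^{-2}$.

Discard the $O(n)$ solutions for which $i\omega$ is within $n^{-2}$ of some $z_j$. For each $j$, the $k$-th nearest remaining point $i\omega$ is at distance at least $ckn^{-2}$ from $z_j$. Summing over the remaining points gives
$$\sum_\omega\log^+\frac1{|i\omega-z_j|}\le Cn^2 .$$
By (17), the average of the nonnegative numbers $-\log|\beta_n(\omega)|$ over these points is at most $Cn$. At least half of them are therefore at most $2Cn$. This proves part (3). ∎

**Proof of Theorem 1.** Take $S=1$. Since $\alpha_n\asymp n^2$, assertion (1) follows from the three parts of Theorem 2.

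For assertion (2), note that $\Phi(i)>\Phi(0)$. So for large $n$, the range of $\alpha_n$ contains $[A_1n^2,A_2n^2]$, with fixed $0<A_1<A_2$. These intervals cover a half-line $[\alpha_*,\infty)$. The values taken by the functions $\alpha_n$ at the zeros of the corresponding $\beta_n$ form a locally finite set. Every other $\alpha\ge\alpha_*$ gives an unstable eigenvalue by Theorem 2(1). ∎

## References

[AC] J. Aguilar, J.-M. Combes, A class of analytic perturbations for one-body Schrödinger Hamiltonians, *Comm. Math. Phys.* 22 (1971).

[BCMV] M. Berti, L. Corsi, A. Maspero, P. Ventura, Infinitely many isolas of modulational instability for Stokes waves, arXiv:2405.05854.

[BM] T. Bridges, A. Mielke, A proof of the Benjamin–Feir instability, *Arch. Ration. Mech. Anal.* 133 (1995).

[BMR] M. Berti, A. Maspero, A. M. Radakovic, McLean resonances and 3d spectral instability of Stokes waves, arXiv:2607.01939.

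[BMV] M. Berti, A. Maspero, P. Ventura, Full description of Benjamin–Feir instability of Stokes waves in deep water, *Invent. Math.* 230 (2022).

[CNS1] R. Creedon, H. Q. Nguyen, W. Strauss, Proof of the transverse instability of Stokes waves, *Ann. PDE* 11 (2025), 4; arXiv:2312.08469.

[CNS2] R. Creedon, H. Q. Nguyen, W. Strauss, Transverse instability of Stokes waves at finite depth, arXiv:2408.07169.

[DMP] S. Dyachenko, R. Marangell, D. Pelinovsky, Recurrent bifurcations of stability spectra for steep Stokes waves in a deep fluid, arXiv:2604.12269.

[DP] S. Dyachenko, D. Pelinovsky, Bifurcations of unstable eigenvalues for Stokes waves derived from conserved energy, *Physica D* 483 (2025), 134925.

[HY] V. M. Hur, Z. Yang, Unstable Stokes waves, *Arch. Ration. Mech. Anal.* 247 (2023).

[JRSY] Z. Jiao, L. M. Rodrigues, C. Sun, Z. Yang, Small-amplitude finite-depth Stokes waves are transversally unstable, *Comm. Math. Phys.* 406 (2025), 255.

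[KN] G. Keady, J. Norbury, On the existence theory for irrotational water waves, *Math. Proc. Cambridge Philos. Soc.* 83 (1978).

[Le] H. Lewy, A note on harmonic functions and a hydrodynamical application, *Proc. Amer. Math. Soc.* 3 (1952).

[Mc] J. W. McLean, Instabilities of finite-amplitude water waves, *J. Fluid Mech.* 114 (1982).

[NS] H. Q. Nguyen, W. Strauss, Proof of modulational instability of Stokes waves in deep water, *Comm. Pure Appl. Math.* 76 (2023).

[PK] V. L. Pokrovskii, I. M. Khalatnikov, On the problem of above-barrier reflection of high-energy particles, *Soviet Phys. JETP* 13 (1961).

[To] J. F. Toland, Stokes waves, *Topol. Methods Nonlinear Anal.* 7 (1996).
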